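\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sz}{\operatorname{Sz}}
\newcommand{\GaL}{\operatorname{\Gamma L}}
\newcommand{\PGaL}{\operatorname{P\Gamma L}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}

\begin{document}

\title[Affine groups and Brauer's $k(B)$-conjecture]{Conjugacy classes in affine groups and Brauer's $k(B)$-conjecture for odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that an affine group $GV$ in characteristic $p$ has at most $|V||G|_p$ conjugacy classes, with no assumption on the linear group $G$. Combining the method with the recent proof of the blockwise Alperin weight conjecture, we prove Brauer's $k(B)$-conjecture for every finite group and every odd prime.
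\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite vector space of characteristic $p$, let $G\le\GL(V)$, and write $k(X)$ for the number of conjugacy classes of a group $X$. If $p\nmid|G|$, then $k(GV)\le|V|$. The proof of this was completed in \cite{GMRS}, and \cite{Sc} tells the whole story. Interest in the bound came from Brauer's conjecture \cite[Problem 20]{Br} that the number $k(B)$ of irreducible characters in a $p$-block $B$ is at most the order of a defect group. For $p$-solvable groups the two statements are equivalent \cite{Nag}.

For general groups one needs a non-coprime version. The bound $|V|$ is then false: Fulman and Guralnick \cite{FG2} show that $q^n<k(\operatorname{AGL}(n,q))<2q^n$ for $n\ge2$. Our first theorem is the version that Brauer's conjecture predicts.

\begin{theorem}\label{affine}
Let $p$ be odd and let $X$ be a finite group with $C_X(O_p(X))\le O_p(X)$. Then $k(X)\le|X|_p$. In particular $k(GV)\le|V||G|_p$ for every $G\le\GL(V)$.
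\end{theorem}

Our main theorem is the conjecture itself for all odd primes, including $3$ and $5$.

\begin{theorem}\label{main}
Let $p$ be odd and let $B$ be a $p$-block of a finite group with defect group $D$. Then $k(B)\le|D|$.
\end{theorem}

Both proofs use the coprime $k(GV)$ theorem and the classification of finite simple groups. Theorem \ref{main} also uses the blockwise Alperin weight conjecture, proved in the recent preprint \cite{OAI}. Theorem \ref{affine} does not depend on that preprint. We claim nothing for $p=2$.

Brauer and Feit \cite{BF} proved that $k(B)\le\frac14|D|^2+1$, and many special defect groups are treated in \cite{Sa}. Malle \cite{Mal} showed that for $p\ge5$ a minimal counterexample is not quasisimple, but a reduction to simple groups was lacking (see \cite{Mo}). A fusion system form of the conjecture is posed in \cite{KLLS}. For the non-coprime $k(GV)$ problem, Guralnick and Tiep \cite{GT} treated most almost quasisimple groups, and \cite{GM,FG2} contain further cases. Our comparison of the class number of a subgroup with its index is in the spirit of \cite{GT}.

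The idea behind Theorem \ref{affine} is to remove the composition factors that are not $p$-solvable, starting at the top of the group. We replace each such factor $L$ by a weighted average of $p'$-subgroups and lose at most a factor $0.58|L|_p$. The saving pays for the permutations of the factors, and we never have to look at the module. For Theorem \ref{main} we remove the components of the group in a similar way. The weight conjecture lets us assume that their fusion systems have no noncentral normal subgroup, and this provides the saving.

Section \ref{prelim} collects preliminaries. Section \ref{subgroups} bounds class numbers of subgroups of almost simple groups, and Section \ref{covers} proves Theorem \ref{affine}. Section \ref{reduction} reduces Theorem \ref{main} to almost simple groups. Section \ref{local} treats defect groups with an abelian subgroup of index $p$, and Section \ref{simple} finishes the proof. Several arguments end with a finite check against published tables. Unreferenced data on individual groups come from \cite{At,Bre}.

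\section{Preliminaries}\label{prelim}

Throughout, $p$ is an odd prime and $c=5^{1/3}$, so $1/c>0.584$. For a complex $2$-cocycle $\alpha$ of $G$, let $k_\alpha(G)\le k(G)$ be the number of irreducible $\alpha$-projective characters, and let $z_\alpha(G)$ be the number of those of $p$-defect zero. The first lemma is well known \cite{Ga}.

\begin{lemma}\label{gal}
If $H\le G$, then $k_\alpha(H)/|G:H|\le k_\alpha(G)\le|G:H|k_\alpha(H)$. If $N\unlhd G$, then at most $l\,k(G/N)$ irreducible characters of $G$ lie over an orbit of length $l$ in $\Irr(N)$. In particular $k(G)\le k(N)k(G/N)$.
\end{lemma}

\begin{theorem}[\cite{Nag,GMRS}]\label{kgv}
If $X$ is $p$-solvable and $O_{p'}(X)=1$, then $k(X)\le|X|_p$.
\end{theorem}

\begin{theorem}[\cite{LP,GaM}]\label{perm}
If $H\le S_t$, then $k(H)\le2^{t-1}$ and $k(H)\le c^t$. If $t\ge4$, then $k(H)\le c^{t-1}$.
\end{theorem}

For $K\le G$ put $\sigma_G(K)=k(K)/|G:K|$. By Lemma \ref{gal} this increases with $K$, and for $N\unlhd G$,
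\begin{equation}\label{submult}
\sigma_G(K)\le\sigma_N(K\cap N)\,\sigma_{G/N}(KN/N).
\end{equation}

Next we extend the bounds of \cite{FG2} to semilinear groups.

\begin{lemma}\label{semi}
Let $U=\mathbb F_u^m$ and $\SL(U)\le R\le\GaL(U)$. Then $k(R)\le u^m$ and $k(RU)\le(u^{m+1}-1)/(u-1)$.
\end{lemma}

\begin{proof}
For $m=1$, \cite{GM} gives $k(RU)\le u+1$. Let $m\ge2$, $R_0=R\cap\GL(U)$ and $f=|R:R_0|$. By \cite[Section 3]{FG2}, $k(R_0)\le u^m$.

A nontrivial coset $x$ of $R_0$ fixes as many characters of $R_0$ as there are $R_0$-classes in $x$. Let $u_0\le\sqrt u$ be the order of its fixed field. By Lang's theorem $x\GL(U)$ consists of $k(\GL_m(u_0))$ classes under $\GL(U)$, and each meets $x$ in at most $u_0-1$ classes under $R_0$. Since $R/R_0$ is cyclic,
\[ k(R)=\frac1f\sum_{x,y\in R/R_0}|\Irr(R_0)^{\langle x,y\rangle}|\le\frac{u^m}f\Big(1+(f^2-1)\frac{\sqrt u-1}{u}\Big)\le u^m, \]
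because $u\ge2^f$. As in \cite{FG2}, $k(RU)=k(R)+k(R'U')$, where $R'U'$ is a group of the same kind in dimension $m-1$. The second claim follows by induction.
\end{proof}

\begin{lemma}\label{classno}
\begin{enumerate}
\item An almost simple group with socle $L_2(q)$, $L_3(q)$, $U_3(q)$ or $\Sz(q)$ has at most $q+3$, $q^2+q+8$, $q^2+q+4$ or $q+9$ classes respectively. For $L_3(q)$ with $2<q\equiv2\pmod3$ it has at most $q^2+q$.
\item A projective semilinear unitary, symplectic or orthogonal group of dimension $e\ge3$ over $\mathbb F_u$ has at most $u^e/(u-1)$ classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the known class numbers \cite{Mac,FG1} by counting fixed classes as in Lemma \ref{semi}. Garzoni and Gill \cite[Theorem 1.2]{GG} show that an almost simple primitive group of degree $n$ has fewer than $n/2$ classes. The exceptions are alternating groups on subsets, linear groups on points, and a short table. Applying this to singular points gives (2). The small dimensions follow from (1) and \cite{At}.
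\end{proof}

\section{Subgroups with many classes}\label{subgroups}

In this section and the next, $A$ is almost simple with socle $L$. Let $\sigma(A)$ be the maximum of $\sigma_A(K)$ over the subgroups $K$ not containing $L$. Let $\mathcal L$ be the list
\[ L_4(3),\ U_4(2),\ U_5(2),\ \Sp_6(2),\ \Omega_8^+(2),\ \Omega_8^-(2),\ G_2(3),\ G_2(4),\ {}^2F_4(2)'. \]

\begin{prop}\label{sigma}
\begin{enumerate}
\item If $L$ is sporadic, $L_2(q)$, $L_3(q)$ or in $\mathcal L$, then $\sigma(A)\le1$, except that $\sigma(S_6)=7/6$. If $L$ is $U_3(q)$ or $\Sz(q)$, then $\sigma(A)\le1/2$.
\item If $L$ is classical, then $\sigma(A)\le2$, or $\sigma(A)\le3$ if $A$ involves triality.
\item If $L$ is exceptional, then $\sigma(A)\le3$. Here $3$ is to be replaced by $4$ for $E_7$, by $5$ for $E_8$, and by $6$ for $F_4$ and untwisted $E_6$ if $A$ involves a graph automorphism.
\end{enumerate}
\end{prop}

We use induction on $|L|$. We may assume that $K$ is maximal and $KL=A$, and we put $n=|A:K|$. Section \ref{nonpar} treats small groups and non-parabolic subgroups. Sections \ref{parcl} and \ref{parex} treat parabolic subgroups.

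\subsection{Small groups and non-parabolic subgroups}\label{nonpar}

We use two general bounds: $k(K)^2\le|K||F(K)|$ for every $K$ \cite{GR}, and $k(K)\le|K|^{0.41}$ for almost simple $K$ \cite[Section 9]{FG1}.

For sporadic groups, either the first bound or $k(K)\le|F(K)|k(K/F(K))$ gives $k(K)\le n$. The exception is $n=77$ for $M_{22}$, where we use $k(2^4{:}S_6)=21$ from \cite{FG2}. The groups in $\mathcal L$ are read from the tables. The tables also give $\sigma=1,\frac{11}7,\frac98,\frac{15}8$ for $A_7,S_7,A_8,S_8$.

For $L_2(q)$ and $L_3(q)$, Lemma \ref{semi} deals with the stabilizers of points. The Borel subgroups of $\operatorname{PGL}_3(q)$, $\operatorname{PGU}_3(q)$ and $\Sz(q)$ have $q^2+q-1$, $q^2+q+1$ and $q+2$ classes. Lemma \ref{gal} deals with their normalizers and with the other maximal subgroups, listed in \cite{BHR}. For $q\le16$ one uses the tables or counts fixed classes. This proves (1).

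Now let $L$ be any other group of Lie type and let $K$ be non-parabolic. If $\sigma_A(K)>1$, then $|K|^2>|A|$, so $K$ is on the lists of large maximal subgroups in \cite{AB,YLLC}.

Suppose first that $K$ is not a subspace stabilizer in any classical description of $L$. Here we count $\mathrm O_d^\pm(q)<\Sp_d(q)$, and images under graph automorphisms, as subspace stabilizers. The orders on the lists show that either $|K||F(K)|\le4n^2$, or $|K|^{0.41}\le n$ and $K$ is almost simple modulo a normal subgroup of order at most $2$. In both cases $k(K)\le2n$.

Otherwise $K$ is itself a classical group, or it acts projectively on two summands of dimensions $d_1\le d_2$. The kernel has order at most $q+1$, and at most $2$ in the symplectic and orthogonal cases. Lemmas \ref{gal}, \ref{semi} and \ref{classno} give $k(K)\le2n$. The closest case is $d_1=1$ for $U_d(q)$, where $k(K)\le q^{2d-2}/(q-1)$ and $n>q^{2d-2}/2$.

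\subsection{Parabolic subgroups of classical groups}\label{parcl}

Let $K$ be parabolic with unipotent radical $Q$, and let $R=K/Q$. Let $V$ be the dual of an abelian $K$-invariant quotient of $Q$. Lemma \ref{gal} and Clifford theory give
\begin{equation}\label{kappa}
\sigma_A(K)\le\kappa\,\frac{|Q|}n\le\kappa,\qquad\text{where }\kappa=\frac1{|V|}\sum_{v\in V}\sigma_R(R_v).
\end{equation}

Let the natural module of $L$ be over $\mathbb F_u$. Its dimension is at least $4$, and at least $7$ in the orthogonal case. Assume first that $A$ acts semilinearly. Then $K$ fixes a totally singular $m$-space $U$. Let $e$ be the dimension of $U'=U^\perp/U$. For linear groups $U'$ is the quotient by $U$, and by duality we take $m\ge e$. Up to duals, we take $V=U\otimes U'$ if $e>0$ and $V=Q$ if $e=0$.

\emph{Case $e=1$.} Lemma \ref{semi} gives $\kappa\le u/(u-1)\le2$, and it gives $\sigma_A(K)\le1$ for linear groups.

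\emph{Case $m,e\ge2$.} Let $\bar R=R/N$ be the projective group induced on $U'$, so that $\SL(U)\le N\le\GL(U)$. If $v$ has rank $j$ with $0<j<m$, then $N_v$ has index $|\GL_j(u)|\binom mj_u$ in $N$. Lemma \ref{semi} gives
\[ k(N_v)\le u^{(j-1)(m-j)}(u^{m-j+1}-1)/(u-1). \]
If $j=m$, then $N_v=1$. Hence $\sigma_N(N_v)\le1/(u-1)$ for $j=1$, and $\sigma_N(N_v)\le\frac87|\SL_j(u)|^{-1}$ for $j\ge2$.

The image of $R_v$ in $\bar R$ fixes a $j$-space. Put $s=2$ if $e\ge3$ and $\bar R$ is almost simple, and $s=k(\bar R)$ otherwise. By \eqref{submult} and induction,
\[ \kappa\le u^{m-me}k(\bar R)+s\left(\frac{(u^m-1)(u^e-1)}{(u-1)^2u^{me}}+\frac8{7|\SL_2(u)|}\right). \]
With Lemma \ref{classno} and \eqref{kappa}, this gives $\sigma_A(K)\le2$. It gives $\sigma_A(K)\le1$ if $L$ is linear or $\mathrm P\Omega_8^+(q)$. The tightest cases are $\Omega_{10}^+(2)$ with $m=3$ and $k(\bar R)\le9$, and $\mathrm P\Omega_8^+(3)$ with $m=2$, $k(\bar R)\le25$ and $n=36400$.

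\emph{Case $m=1$ or $e=0$.} Let $Z\le R$ be the group of scalars on $V$. For $v\ne0$ we have $R_v\cap Z=1$, and the image of $R_v$ in $R/Z$ has $\sigma\le2$ by induction. (When $U'$ is a unitary plane this follows from the case of $L_2(q)$.) So $\kappa\le k(R)/|V|+2/|Z|$. Lemmas \ref{semi} and \ref{classno} give $k(R)\le|V|$, so we are done if $Z\ne1$. If $Z=1$, they give $k(R)\le2|V|/u$, and we use $n\ge(1+1/u)|Q|$.

Graph automorphisms of $L_d(q)$ and trialities multiply the bound $1$ by at most $2$ and $3$. If $L=\Sp_4(q)$ and $K\cap L$ is a Borel subgroup, then Lemmas \ref{gal} and \ref{semi} give $k(K)\le2q^3(q+1)\le2n$. This proves (2).

\subsection{Parabolic subgroups of exceptional groups}\label{parex}

Graph automorphisms of untwisted groups cost a factor $2$, so assume there are none. Take $V$ irreducible in \eqref{kappa}. Let $R_1,\dots,R_j$ be the quasisimple components of $R$ and let $N$ be their centralizer. No $R_i$ fixes a nonzero vector, and the bounds above give $k(R)\le|V|$.

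The group $N$ is contained in some $\GaL_1$, or it has a normal subgroup $\SL_2(2)$ or $\SL_2(3)$ whose composition factors on $V$ are natural. In both cases $\sigma_N(N_v)\le1$ for $v\ne0$. Moreover $\sigma_N(N_v)\le1/2$ if $q=9$ or $L=G_2(3^f)$.

Let $A_i$ be the almost simple group induced on $R_i$. We apply \eqref{submult} repeatedly to the image of $R_v$ in $R/N$, each time projecting to an $A_i$ whose socle is not covered. This is possible unless two isomorphic factors are linked diagonally, and such a pair contributes less than $1$. Thus
\[ \kappa\le1+\max_{v\ne0}\sigma_N(N_v)\prod_i\max(1,\sigma(A_i)). \]
At most one $R_i$ is not covered by (1), except for the Levi type $A_4A_3$ in $E_8$. The value $\sigma(S_6)=7/6$ arises only for $q=9$. Part (3) follows by induction. \qed

\section{Bounds for affine groups}\label{covers}

Section \ref{method} explains how to pass to $p'$-subgroups. Sections \ref{alt} and \ref{lie} bound the cost of doing so, and Section \ref{pfaffine} proves Theorem \ref{affine}.

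\subsection{Covers}\label{method}

For $H,K\le A$ and a cocycle $\alpha$ of $K$, put
\[ f_H(K,\alpha)=\frac1{|A|}\sum_{g\in A}\frac{k_\alpha(H^g\cap K)}{|H^g:H^g\cap K|}. \]
A \emph{cover} is a formal sum $\sum\lambda_i[H_i]$ of $p'$-subgroups, with $\lambda_i\ge0$, such that for all $K$ and $\alpha$,
\begin{equation}\label{cover}
k_\alpha(K)/|A:K|\le\sum_i\lambda_if_{H_i}(K,\alpha).
\end{equation}
Let $\omega(A)$ be the least value of $\sum\lambda_i$ over all covers.

\begin{lemma}\label{pass}
If $X/M=A$, then there is a $p'$-subgroup $Y/M$ of $A$ with $k(X)\le\omega(A)k(Y)$.
\end{lemma}

\begin{proof}
Each $\theta\in\Irr(M)$ has a stabilizer $K\le A$ and a Clifford cocycle $\alpha$. Sum \eqref{cover} over all $\theta$. The left side becomes $k(X)$, and $f_{H_i}$ becomes the class number of the preimage of $H_i$.
\end{proof}

Call an abelian $p'$-subgroup $H\le L$ \emph{admissible} if every cohomology class of $L$ is trivial on it. This holds if $H$ is cyclic or has order prime to that of the Schur multiplier. Then $f_H(K,\alpha)=|H|$ whenever $K\ge L$. Since $f_1=1$, we get
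\begin{equation}\label{basic}
\omega(A)\le\sigma(A)+\frac{k(A)-\sigma(A)}{|H|}\le k(A).
\end{equation}

\begin{prop}\label{omega}
If $p$ divides $|L|$, then $\omega(A)\le0.58|L|_p$. If moreover $p\ge5$ and $L$ is a section of the Weyl group $W(E_8)$, then $\omega(A)\le0.55|L|_p$.
\end{prop}

For $|L|_p=3,5,7,9,11,13$ the first bound is $1.74$, $2.9$, $4.06$, $5.22$, $6.38$, $7.54$. The second concerns $A_5,\dots,A_9$, $L_2(7)$, $L_2(8)$, $U_3(3)$, $U_4(2)$, $\Sp_6(2)$ and $\Omega_8^+(2)$. It can be read off from the covers below.

\subsection{Sporadic and alternating groups}\label{alt}

For sporadic groups, use \eqref{basic} with a largest cyclic $p'$-subgroup. The tight cases are $1+\frac{14}{19}$ for $J_1$ with $p=3$, and $1+\frac{20}{11}$ for $M_{12}.2$ and $M_{22}.2$ with $p=5$. This fails only for $Fi_{22}.2$ with $p=7$. There we take $H=2^{10}$, which is admissible because $M_{22}$ preserves no nonzero bilinear form on it.

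Let $L=A_n$ with $n\le8$. If $p=3$ and $n\ge6$, use \eqref{basic} with $C_5$ or $C_7$. Otherwise use the following covers, in which $C_4\le L$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{lll}
A&p&\text{cover}\\ \hline
A_5&3&\frac45[1]+\frac{21}{25}[C_5]\\
S_5&3&\frac13[1]+[C_5]+\frac13[D_8]\\
A_5&5&[1]+\frac43[C_3]\\
S_5&5&[1]+[C_6]\\
A_6,\ M_{10}&5&[1]+\frac74[C_4]\\
S_6,\ \operatorname{PGL}_2(9),\ \PGaL_2(9)&5&\frac76[1]+\frac43[C_3^2]+\frac14[C_4]\\
A_7&5,7&[1]+\frac43[C_6]\\
S_7&5,7&\frac{11}7[1]+\frac98[C_{12}]\\
A_8&5,7&\frac98[1]+\frac32[C_3^2]\\
S_8&5,7&[1]+\frac43[C_3^2\times S_2]
\end{array}
\]
In most rows only the subgroups $K\ge L$ need checking. In the second row $f_{C_5}\ge\frac15$, so one must also check $S_4$, $5{:}4$ and $S_3\times S_2$. For these, $f_{D_8}=\frac75$ (or $\frac35$ if $k_\alpha=3$), $f_{C_5}=1$ and $f_{D_8}\ge\frac3{10}$ respectively. In the sixth row, a class nontrivial on $C_3^2$ forces $K\le M_{10}$ and $k_\alpha(K)\le7$. In the last row one must also check $S_7$, where $f_H\ge2$.

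Let $n\ge9$ and let $\pi$ be the partition function. If $p=3$, then $\pi(n)\le0.58|L|_3$ unless $n=11$, where we use \eqref{basic} with $C_{11}$ and $\sigma(A)\le\frac{42}{11}$.

For $p\ge5$ let $H$ be generated by $\lfloor n/3\rfloor$ disjoint $3$-cycles. We claim that $[1]+\frac{\pi(n)}{|H|}[H]$ is a cover. Its total is below $2.12$ for $n=9$ and below $3.08$ always.

By \cite[Theorem 5.2A]{DM}, either $|A:K|\ge c^{n-1}\ge k(K)$, or $A_{n-j}\le K\le S_{n-j}\times S_j$ with $j<n/2$. In the second case $\sigma_A(K)\le\pi(j)\pi(n-j)/\binom nj$, which is at most $1$ if $n-j\le7$. If $n-j\ge8$, then $\alpha$ is trivial on $H^g\cap A_{n-j}$, so $f_H(K,\alpha)\ge|H|/9^j$. It remains to see that
\[ \pi(j)\pi(n-j)\le\binom nj\big(1+9^{-j}\pi(n)\big). \]
If $n>9j$, then $\binom nj\ge9^j\pi(j)$. If $n\le9j$ and $j\ge4$, the left side is at most $\binom nj$. The remaining cases have $n\le27$ and are checked directly.

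\subsection{Groups of Lie type}\label{lie}

Let $L$ be defined over $\mathbb F_q$, and suppose first that $p\nmid q$.

\emph{$L_2(q)$ with $q\ge7$, $q\ne9$.} Let $U$ be a Sylow subgroup of order $q$. Then \eqref{basic} gives $\omega\le2+2/q$, which suffices unless $|L|_p=3$. In that case, for $q\ge11$, use $\frac12[1]+(1+\frac5{2q})[U]$. By Lemma \ref{semi} and Dickson's list, the only $K\not\ge L$ with $\sigma_A(K)>\frac12$ is $N_A(U)$. This group preserves no nonzero alternating form on $U$, so $f_U\ge q/(q+1)$. For $L_2(7)$ and $\operatorname{PGL}_2(7)$ use $\frac57[1]+[U]$ and $\frac5{14}[1]+\frac97[U]$.

\emph{$L_3(q)$ with $q\ne2,4$.} Let $Q_1,Q_2$ be the radicals of order $q^2$. Then \eqref{basic} with $Q_1$ suffices unless $|L|_p=3$, in which case $q\equiv2\pmod3$. If $A\not\le\PGaL_3(q)$, then $\sigma(A)\le\frac12$ and \eqref{basic} gives $1.7$. Otherwise use $\frac12[1]+\frac{q+1}{2q}([Q_1]+[Q_2])$.

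To check this cover, note that a proper subgroup $Q_iJ$ of $N_A(Q_i)$ has $\sigma_A\le\frac12$. This follows from Lemma \ref{semi} if $J\ge\SL_2(q)$. For other $J$, summing over $\Irr(Q_i)$ gives $\sigma_A\le2q/(q^2+q+1)$. So only $N_A(Q_i)$ needs checking. Every cocycle of this group is trivial on $Q_i$, so $f_{Q_1}+f_{Q_2}\ge(q^2+1)/(q^2+q+1)$, and this is enough.

\emph{$L_3(4)$.} Here $k(A)\le28$. If $p=3$ or $|A:L|\le2$, use \eqref{basic} with $C_7$ or $C_5$; in the latter case $k(A)\le14$. A cohomology class of $L$ is trivial on $Q_1$ unless its order is divisible by $4$, and then its stabilizer in $\Out(L)$ has order at most $2$. For $p=5$ use $[1]+[Q_1]+\frac57[C_7]$ if $|A:L|=4$, when $k(A)=22$. Otherwise use $[1]+1.56[Q_1]+0.31[C_7]$. For $p=7$ replace $[C_7]$ by $\frac75[C_5]$.

\emph{$U_3(q)$ and $\Sz(q)$.} Use \eqref{basic} with $\sigma(A)\le\frac12$. For $U_3(q)$ take $|H|=(q+1)^2$ if $|L|_p=3$, and $|H|=q^2$ otherwise. For $\Sz(q)$ take $H$ cyclic of order at least $q-1$.

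\emph{The list $\mathcal L$, $F_4(2)$ and ${}^2E_6(2)$.} For the six classical groups in $\mathcal L$, take $|H|=81,27,81,27,81,64$ respectively. For the other three take $H$ cyclic. For $F_4(2)$ take $H=3^4$, and for ${}^2E_6(2)$ take $H=2^8\le\Omega_{10}^-(2)$. If $p=3$ divides $|H|$, the bound $\omega(A)\le k(A)$ suffices.

\emph{All other groups.} Take $H$ abelian and unipotent, as in the following table.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{llll}
L&|H|&k(A)/|H|\le&|L|_p\ge\\ \hline
L_d,\ \operatorname{PSp}_d,\ \mathrm P\Omega_d&q^{\lfloor d^2/4\rfloor},\ q^{d(d+2)/8},\ q^{d-2}&1.05&5\\
U_{2m},\ U_{2m+1}&q^{m^2},\ q^{m^2+1}&1.05&5\\
\mathrm P\Omega_8^+,\ G_2,\ {}^2G_2&q^6,\ q^3,\ q^2&1.05&7\\
{}^3D_4,\ {}^2F_4&q^5&4&13\\
F_4,\ {}^2E_6,\ E_n&q^9,\ q^{12},\ q^{16}&1/3&11
\end{array}
\]
When $|L|_p=5$ the ratio $k(A)/|H|$ is at most $0.9$. These ratios follow from Lemma \ref{semi}, from \cite{GG} applied to singular points, and from $k(A)\le k(A/L)k(L)$ with the values in \cite{FG1,Mac}. Here $L_4$, $U_4$ and $\operatorname{PSp}_4$ are viewed as orthogonal groups. For $U_5(3)$, $U_5(4)$, $\Sp_4(4)$ and $\Sp_4(8)$ one counts fixed classes as in Lemma \ref{semi}.

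The multiplier has order prime to $q$ except for $U_4(3)$, $U_6(2)$ and $\Omega_7(3)$. In those cases $N_L(H)$ preserves no nonzero alternating form on $H$. So $H$ is admissible, and \eqref{basic} and Proposition \ref{sigma} apply.

Finally let $p\mid q$. The same estimates give
\begin{equation}\label{defchar}
k(A)\le0.58|L|_p\quad\text{if $L$ has twisted rank at least $2$}.
\end{equation}
For $L_2(q)$ use \eqref{basic} with $|H|=(q+1)/2$. For $U_3(q)$ and ${}^2G_2(q)$ take $|H|=2$. This proves Proposition \ref{omega}. \qed

\subsection{Proof of Theorem \ref{affine}}\label{pfaffine}

Let $X$ be a minimal counterexample. Every subgroup containing $O_p(X)$ satisfies the hypothesis, and $X$ is not $p$-solvable by Theorem \ref{kgv}. Choose a normal subgroup $M\ge O_p(X)$ maximal such that $X/M$ is not $p$-solvable. Then $X/M$ has a minimal normal subgroup $L_1\times\dots\times L_t$, with each $L_i\cong L$ nonabelian simple of order divisible by $p$.

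Let $X_0$ be the kernel of the action on the factors, so $k(X)\le c^tk(X_0)$. Apply Lemma \ref{pass} to the almost simple group that $X_0$ induces on $L_1$. We get a subgroup $X_1\ge M$ which covers $L_2,\dots,L_t$, induces a $p'$-group on $L_1$, and has $k(X_0)\le c^{-1}|L|_pk(X_1)$. After $t$ such steps, minimality gives
\[ k(X)\le|L|_p^t\,k(X_t)\le|L|_p^t\,|X_t|_p\le|X|_p. \]
This contradiction proves the theorem. \qed

\section{Reduction to almost simple groups}\label{reduction}

Let $B$ be a block with defect group $D$ and fusion system $\F$, and put $\rho(B)=k(B)/|D|$. Our references are \cite{Nav,AKO}.

The theorem of \cite{OAI} says that in every block of every finite group, the number of irreducible Brauer characters equals the number of conjugacy classes of weights. Summing this over the subsections of $B$ gives the following formula (see \cite{KLLS}):
\begin{equation}\label{weights}
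k(B)=\sum_Q\ \sum_{v\in Z(Q)/\Out_\F(Q)}z_{\alpha_Q}(\Out_\F(Q)_v).
\end{equation}
Here $Q$ runs over the classes of $\F$-centric subgroups, and the $\alpha_Q$ are the K\"ulshammer--Puig classes.

In this section we deduce Theorem \ref{main} from the following statement, which is proved in Section \ref{simple}.

\begin{theorem}\label{almost}
Let $G$ be a central $p'$-extension of an almost simple group whose socle has index prime to $p$. If $B$ is a block of $G$ with $D\ne1$ and $O_p(\F)=1$, then $\rho(B)\le1/c$.
\end{theorem}

\begin{lemma}\label{pprime}
Let $G/N$ be a solvable $p'$-group and let $B$ cover the block $b$ of $N$. Suitably chosen fusion systems of $B$ and $b$ on $D$ have the same groups $O^{p'}(\Aut_\F(Q))$ for all $Q\le D$. Hence they have the same $O_p(\F)$.
\end{lemma}

\begin{proof}
We may assume that $|G:N|$ is prime. Choose the Brauer pairs $(Q,E_Q)$ of $B$ and $(Q,e_Q)$ of $b$ so that $E_Q$ covers $e_Q$. Then $N_G(Q,E_Q)\le C_G(Q)N_G(Q,e_Q)$, and all $p$-elements lie in $N$. This gives one inclusion. The blocks covering $e_Q$ are permuted transitively by $\Irr(G/N)$, and this action commutes with conjugation. So the $p$-elements of $N_N(Q,e_Q)$ fix $E_Q$, which gives the other. The last claim follows from Alperin's fusion theorem.
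\end{proof}

\begin{lemma}\label{hall}
Suppose that every chief factor of $G/N$ has order $p$ or prime to $p$. Then there are a $p'$-subgroup $H/N$ and a block $B_1$ of $H$ with $\rho(B)\le\rho(B_1)$, such that $B$ and $B_1$ cover a common block of $N$.
\end{lemma}

\begin{proof}
We use induction on $|G:N|$. If $p$ divides $|G:N|$, there is a normal subgroup $M\ge N$ with $G/M=C_p\rtimes C_e$, the action being faithful. By the Fong--Reynolds theorem we may assume that $B$ covers a stable block $b$ of $M$. Its defect groups have order $|D|/p$.

If $C_p$ fixes every character of $b$, then $k(B)\le p\,k(b)$, since each subgroup of $G/M$ has at most $p$ classes. So $\rho(B)\le\rho(b)$. Otherwise some character of $b$ lies in a regular orbit of $H/M=C_e$. Then a unique block $B_1$ of $H$ covers $b$. Every character of $B$ lies over a character of $B_1$, so $k(B)\le p\,k(B_1)$ and $\rho(B)\le\rho(B_1)$.
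\end{proof}

The next lemma removes one component.

\begin{lemma}\label{remove}
Let $L\unlhd G$ be quasisimple and let $C=C_G(L)$. Suppose that $B$ covers a stable block $b$ of $L$ with noncentral defect group $P$, and that $O_p(\F_b)\le Z(L)$. Then there are a subgroup $Y$ with $C\le Y\le N_G(P)$ and a block $B'$ of $Y$ with $\rho(B)\le\rho(B')/c$. Moreover $B$ and $B'$ cover a common block of $C$.
\end{lemma}

\begin{proof}
Since $p$ is odd, Lemma \ref{hall} applies to $G/LC\le\Out(L)$. So we may assume that $G/LC$ is a $p'$-group. Then $D=P(D\cap C)$ and $P\cap C=Z$, where $Z=Z(L)_p$.

Let $(P,e)$ be a $B$-Brauer pair. All such pairs are conjugate, since $P$ is strongly closed. Let $Y$ be generated by $C_G(P)$ and the $p'$-elements of $N_G(P,e)$ that centralize $P/Z$. We claim that $Y/C_G(P)$ is a $p'$-group. If it is nontrivial, then $Z\not\le\Phi(P)$, so $P$ is not a Sylow subgroup of $L$. Hence $Z$ is cyclic, and it is a direct factor of $P$. So no nontrivial inner automorphism of $P$ centralizes $P/Z$. The inner automorphisms form a Sylow subgroup of $\Aut_\F(P)$, and the claim follows. Let $B'$ be a block of $Y$ covering $e$. It has defect group $Z(P)(D\cap C)$.

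For $\mu\in\Irr(C)$, the characters of $G$ over $\mu$ correspond to the characters of a central extension $\hat G$ of $G_\mu/C$ over a fixed central character. The blocks of $\hat G$ partition them into \emph{$\mu$-blocks}, and each $\mu$-block lies in one block of $G$ \cite{Ri}. So $\Irr(B)$ is a disjoint union of sets $\beta$, indexed by the $G$-classes of pairs $(\mu,\beta)$.

We first show that $|\beta|\le|P:Z|/c$. The number $|\beta|$ is the rank of the centre of a block of a twisted group algebra over a $p$-adic ring. This is at most the dimension of the centre of its reduction modulo $p$. That reduction is a block of $\hat G/Z(\hat G)_p$ with defect group $P/Z$. By Lemma \ref{pprime}, Theorem \ref{almost} applies to it.

Next we count the pairs. By Brauer's first main theorem in $\hat G$, $\beta$ has a Brauer correspondent $\beta_1$, which is a $\mu$-block of $N_G(P)$. Let $\psi\in\beta_1$. By \cite[Corollary 6.4]{Nav} in $\hat G$, the $\beta$-part of $\psi^G$ has degree with $p$-part $\psi^G(1)_p$, and the other $\mu$-blocks give larger $p$-parts. The same corollary in $G$ now shows that the block of $\psi$ induces to $B$. So it covers $e$.

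After conjugating by $N_G(P)$, we may therefore assume that $\beta_1$ lies over a $\mu$-block $\gamma\subseteq\Irr(B')$. The pair $(\mu,\gamma)$ determines $\beta_1$, and hence $\beta$. Indeed, the relevant block idempotents are supported on $p'$-elements that fix $e$ and centralize $P/Z$, and these lie over $Y$. Finally, by the claim $Y$ centralizes a subgroup of $Z(P)$ covering $Z(P)/Z$, so $|\gamma|\ge|Z(P):Z|$. Thus
\[ k(B)\le\frac{|P:Z|}c\cdot\frac{k(B')}{|Z(P):Z|}=\frac{|D|\,\rho(B')}c.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a counterexample with $|G:O_{p'}(Z(G))|$ minimal. By the Fong reductions and \cite{KP}, every block of a normal subgroup $N$ covered by $B$ is stable, and it is nilpotent only if $N\le Z(G)O_p(G)$.

Let $R=O_p(\F)$. The block $e_R$ of $N_G(R,e_R)$ also has fusion system $\F$. It has the same K\"ulshammer--Puig classes, since these agree on centric subgroups containing $R$ and $\alpha_Q$ is a restriction of $\alpha_{QR}$. By \eqref{weights} it is also a counterexample. Hence $R=O_p(G)$.

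If $G$ has no components, then Theorem \ref{affine} applies to $X=G/O_{p'}(G)$, and $k(B)\le k(X)\le|D|$. So let $L_1,\dots,L_t$ be the components, with $t\ge1$. Their blocks covered by $B$ have noncentral defect groups.

Let $\mathcal E$ be the fusion system of the block of $L_1\cdots L_t$. Each $\F$-morphism between objects of $\mathcal E$ is an $\mathcal E$-morphism composed with an automorphism of $\mathcal E$ \cite{KS}. So the terms of the upper central series of $O_p(\mathcal E)$ are strongly closed in $\F$. By \cite[Proposition I.4.6]{AKO}, $O_p(\mathcal E)\le O_p(\F)=O_p(G)$. Thus each $L_i$ satisfies the fusion hypothesis of Lemma \ref{remove}.

Let $B_0$ be the block of $\bigcap_iN_G(L_i)$ covered by $B$. By Lemma \ref{gal} and Theorem \ref{perm}, $\rho(B)\le c^t\rho(B_0)$. Apply Lemma \ref{remove} to $L_1,\dots,L_t$ in turn. We reach a block $B_t$ of a proper subgroup containing $Z(G)$, with $\rho(B_0)\le c^{-t}\rho(B_t)$. By minimality $\rho(B_t)\le1$, so $\rho(B)\le1$.
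\end{proof}

\section{Defect groups with an abelian subgroup of index $p$}\label{local}

For a group $G$ acting on an abelian $p$-group $V$, put
\[ \zeta(V,G)=\max_\alpha\sum_{v\in V/G}z_\alpha(G_v). \]
The sum counts the $\alpha$-projective characters of $V^*\rtimes G$ of degree divisible by $|G|_p$. A vector $v$ with $O_p(G_v)\ne1$ contributes nothing. By Theorem \ref{kgv},
\begin{equation}\label{zeta}
\zeta(V,G)\le|C_G(V)||V|\quad\text{if $G$ is a $p'$-group}.
\end{equation}

\begin{lemma}\label{indexp}
Let $\F$ be a saturated fusion system on $S$ with $O_p(\F)=1$. Suppose that $|S|>p^3$ and that $S$ has an abelian subgroup $T$ of index $p$. If $p\ge5$, suppose also that $|S'|\ge p^3$ and that the composition factors of $O^{p'}(\Aut_\F(T))$ are sections of $W(E_8)$.

Choose a fully normalized $Q$ in each class of centric subgroups, and a group $G_Q\le\Out(Q)$ with $O^{p'}(G_Q)=O^{p'}(\Out_\F(Q))$. Then $\sum_Q\zeta(Z(Q),G_Q)$ is at most $|S|/2$ if $p=3$, and at most $|S|/c$ if $p\ge5$.
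\end{lemma}

\begin{proof}
Put $Z=Z(S)$, $Z_2=Z_2(S)$ and $Z_0=Z\cap S'$. If $|S'|=p$, then an $\Aut_\F(S)$-invariant complement to $S'$ in $Z$ is normal in $\F$, by \cite[Lemma 1.11]{Ol}. This forces $|S|=p^3$. So $|T:Z|=|S'|\ge p^2$ and $T$ is unique.

We use the following facts from \cite[Section 2]{COS}. We have $|Z_0|=|Z_2:Z|=|T:ZS'|=p$. So there are at most $p$ classes of subgroups $Z\langle x\rangle$ with $x\notin T$. Every essential subgroup $Q\ne T$ has the form $Z\langle x\rangle$ or $Z_2\langle x\rangle$, and $O^{p'}(\Out_\F(Q))=\SL_2(p)$. In the first case $Q=Z^*\times C_p^2$, with $\SL_2(p)$ trivial on $Z^*$. In the second case $\SL_2(p)$ is trivial on $Z$, and $Z\langle x\rangle$ is not centric.

\emph{The terms with $Q\ne T$.} The kernel of $G_S$ on $Z$ is faithful on $S/T$, by Thompson's $A\times B$ lemma. So $S$ contributes at most $(p-1)|Z|$. A proper nonabelian $Q$ that is not essential contributes nothing, because $\Out_S(Q)$ is normal of order $p$ and centralizes $Z(Q)=Z$.

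The group $\SL_2(p)$ has one character of defect zero. So by \eqref{zeta} an essential $Z_2\langle x\rangle$ contributes at most $|Z|$, and an essential $Z\langle x\rangle$ at most $(p-1)|Z^*|$.

If $Q=Z\langle x\rangle$ is not essential, only vectors outside $Z$ count. A complement to $O_p(G_Q)$ then acts on the $p-1$ nontrivial cosets of $Z/Z_0$ in $Q/Z_0$. The stabilizer of a coset has a fixed point in it and acts with kernel of order at most $p-1$. So $Q$ contributes at most $(p-1)^2|Z|/p$.

Altogether these terms give at most $p(p-1)|Z|$.

\emph{The term $Q=T$.} Let $W=G_T$, $\bar W=W/O_{p'}(W)$ and $M=T^*\rtimes O_{p'}(W)$. Then $|W|_p=p$ and $k_\alpha(M)\le|T|$. Over each projective character of $M$ we count the defect zero projective characters of its stabilizer $K\le\bar W$.

If $W$ is $p$-solvable, then $\bar W\le C_p\rtimes C_{p-1}$. Only orbits of length at least $p$ contribute, and each contributes at most $p-1$. So $\zeta(T,W)\le\frac{p-1}p|T|$.

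Otherwise $\bar W$ is almost simple. If $p\ge5$, then Proposition \ref{omega} and Lemma \ref{pass} give $\zeta(T,W)\le0.55|S|$. So for $p\ge5$ the total is at most $(0.55+(p-1)/p^3)|S|<|S|/c$.

Let $p=3$. The socle of $\bar W$ is $L_2(q)$, $L_3(q)$, $U_3(q)$ or $J_1$. It is generated by two conjugate elements of order $3$ in the first case, and by three in the others \cite{GS}. Since $|Z_0|=3$, such an element has only one nontrivial Jordan block on $\Omega_1(T)$. So the socle is a section of $\GL_4(3)$ or $\GL_6(3)$ respectively, and comparing orders leaves only $A_5$. Now
\[ z_\alpha(K)/|\bar W:K|\le\tfrac5{12}\big(1+f_{C_5}(K,\alpha)\big). \]
Indeed $f_{C_5}$ is $\frac15$, $1$ or $5$, and the left side is then at most $\frac12$, $\frac56$ or $2$. As in Lemma \ref{pass}, $\zeta(T,W)\le\frac56|T|$. So for $p=3$ the total is at most $\frac56|T|+6|Z|\le\frac32|T|=|S|/2$.
\end{proof}

\begin{cor}\label{three}
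Let $p=3$ and let $B$ be a block with $D\ne1$ and $O_3(\F)=1$. Then $\rho(B)\le1/c$ in each of the following cases.
\begin{enumerate}
\item $D$ has an abelian subgroup of index $3$.
\item $D=D_1\times\dots\times D_m$, the group $\Aut_\F(D)$ permutes the $D_i$, and $\F$ has the same groups $O^{3'}(\Aut_\F(Q))$ as a product of systems on the $D_i$ that satisfy Lemma \ref{indexp}.
\end{enumerate}
\end{cor}

\begin{proof}
For $|D|>27$, part (1) is \eqref{weights} and Lemma \ref{indexp}. For $|D|=27$, $\F$ is the fusion system of $L_3(3)$, $L_3(3).2$, ${}^2F_4(2)'$ or $J_4$ \cite{RV}. Then \eqref{weights} is at most $11$, $13$, $13$ or $14$.

In (2), every automorphism in $\F$ of a centric subgroup $Q$ extends to the product $Q^+$ of its projections $Q_i$. So $\Out_{Q^+}(Q)$ is a normal $3$-subgroup of $\Out_\F(Q)$, and it centralizes $Z(Q)$. Hence only subgroups $Q=\prod Q_i$ contribute to \eqref{weights}.

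Passing to the subgroup $G$ of $\Out_\F(Q)$ that fixes each factor costs at most $2^{m-1}$. Apply Clifford theory to the normal subgroups $G\cap\prod_{i\le j}\Out(Q_i)$. This bounds $\zeta(Z(Q),G)$ by the product of the largest possible values of $\zeta(Z(Q_i),G_{Q_i})$. Summing over $Q$ gives $k(B)\le2^{m-1}\prod_i(|D_i|/2)=|D|/2$.
\end{proof}

\section{Almost simple groups}\label{simple}

We now prove Theorem \ref{almost}. Section \ref{easy} treats everything except the groups of Lie type in cross characteristic. Section \ref{tools} gives two lemmas for those groups, which are applied in Sections \ref{classical} and \ref{exceptional}.

Let $A=G/Z(G)$, let $L$ be the quasisimple normal subgroup of $G$, and let $b$ be a block of $L$ covered by $B$. We may assume that $b$ is stable. Since $O_p(\F)=1$, the group $D$ is nonabelian. If $p=3$, Corollary \ref{three} lets us assume that $D$ has no abelian subgroup of index $3$, so $|D|\ge3^5$.

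\subsection{Sporadic groups, alternating groups and defining characteristic}\label{easy}

Let $L$ be sporadic, the Tits group, or an exceptional cover in characteristic other than $p$. We have $|D|\ge125$, so it suffices to have $k(B)\le73$, or $k(B)\le142$ when $p=3$. The tables in \cite{At} show that this holds whenever $|D|<343$. For larger $D$ we use $k(B)\le194$.

A block of weight $w$ of $S_n$, $A_n$ or a double cover has $|D|=p^w(w!)_p$. It has at most twice as many characters as there are $p$-tuples of partitions of total size $w$ \cite{Ols}. Here $w\ge p$, and $w\ge6$ if $p=3$. So $\rho(B)\le2r_w<1/c$ by Lemma \ref{numbers} below.

In defining characteristic $D$ is a Sylow subgroup, and the twisted rank is at least $2$ since $O_p(\F)=1$. So $k(B)\le k(A)\le0.58|D|$ by \eqref{defchar}.

\subsection{Two lemmas}\label{tools}

From now on $L$ is a quotient of $\bG^F$, where $\bG$ is simple and simply connected over $\mathbb F_q$ and $p\nmid q$. Take a regular embedding $\bG\le\tilde\bG$. Let $L^+$ be the largest subgroup of $\tilde\bG^F$ containing $\bG^F$ with index prime to $p$, taken modulo $Z(\bG^F)_p$. Let $b^+$ be a block of $L^+$ over $b$.

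In every case where we use the next lemma, the lift of $b$ to $\bG^F$ has a defect group with a self-centralizing abelian subgroup $T$ that is the only abelian subgroup of its order. Let $(T,e)$ be the corresponding Brauer pair and let $W\le\Aut(T)$ be its automizer.

Let $\Xi\le\Out(L/Z(L))$ be the $p'$-group generated by $G$ and the stabilizer of $b$ in $L^+$. By the Frattini argument it induces a group $\hat W/W$, where $W\unlhd\hat W\le\Aut(T)$. An element of the kernel is represented by a $p'$-automorphism $g$ that centralizes $T$ and fixes $e$. Then $W$ permutes the extensions to $C_{\bG^F}(T)\langle g\rangle$ of the canonical character of $e$. This defines a linear character $\lambda_g$ of $W$, multiplicatively in $g$.

Let $\Gamma$ be the quotient of $\Xi$ by the group of those $g$ with $\lambda_g=1$. Thus $\Gamma$ is an extension of a group $\Gamma_0$ of linear characters of $W$ by $\hat W/W$. For a principal block $\Gamma_0=1$.

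\begin{lemma}\label{gamma}
$\rho(B)\le|\Gamma|\,\rho(b^+)$.
\end{lemma}

\begin{proof}
If $\lambda_g=1$, the extensions give pairwise nonconjugate Brauer pairs on $T$ in $\bG^F\rtimes\langle g\rangle$. By the uniqueness of $T$ they belong to distinct blocks. So $|\langle g\rangle|$ blocks cover $b$, and $g$ acts on $b$ as an inner automorphism \cite{Da}.

Let $G_0$ be the kernel of $G\to\Gamma$. By \cite{Ku}, restriction is a bijection from each block of $G_0$ over $b$ onto $\Irr(b)$. Clifford theory now gives
\[ k(B)\le\sum_{\theta\in\Irr(b)}|\Gamma_\theta|=|\Gamma|\,|\Irr(b)/\Gamma|\le|\Gamma|\,k(b^+).\qedhere \]
\end{proof}

Let $N\ge p$ be a power of $p$ and let $P(x)=\prod_{i\ge1}(1-x^i)^{-1}$. Define
\[ \sum_wk_N(w)x^w=P(x)^N\prod_{j\ge1}P(x^{p^j})^{N-N/p}, \]
\[ r_w=\frac{k_N(w)}{N^w(w!)_p},\qquad r'_w=\frac{k_N(w)+2\sum_{j\ge1}p^{2j}k_N(w/p^j)}{N^w(w!)_p}, \]
where $k_N$ vanishes at non-integers.

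\begin{lemma}\label{numbers}
If $p=3$, then $r_3\le\frac8{27}$ and $r_4,r_5\le\frac{19}{81}$, while $r_w\le\frac1{24}$ and $r'_w\le\frac1{15}$ for $w\ge6$. If $5\le p\le w$, then $r_w\le\frac1{p(p+1)}$ and $r'_w\le\frac1{4p}$.
\end{lemma}

\begin{proof}
The number $k_N(w)$ is a polynomial in $N$ of degree $w$ with nonnegative coefficients, so we may take $N=p$. For $p=3$ and $w=2,\dots,8$ its values are $9,24,57,126,270,546,1071$. For $w\ge9$, putting $x=\frac12$ gives $k_3(w)\le57\cdot2^w$. For $p\ge5$, putting $x=\frac13$ gives $k_p(w)\le1.8^p3^w$. This leaves $k_5(w)=510,1285,3070,7025,15485$ for $w=5,\dots,9$, and $k_7(7)=12411$.
\end{proof}

\subsection{Classical groups}\label{classical}

By \cite{FS1,FS2} and \cite[Theorem 1.4]{E2}, a block of $\tilde\bG^F$ has the same fusion system and the same number of characters as a unipotent block of a connected reductive group with classical factors.

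A factor of weight $w_i<p$ gives a normal subgroup of the fusion system, as does the $p$-part of the centre. So $b^+$ is built from $m\ge1$ factors of weights $w_i\ge p$. The defect group of a factor is a Sylow subgroup of $C_{N_i}\wr S_{w_i}$, or the corresponding section for a special linear or unitary group. Its relative Weyl group is $G(e_i,1,w_i)$ or $G(e_i,2,w_i)$, with $e_i\mid p-1$. The group $T$ is the product of the base groups.

The formulas in \cite{Mal} show that a factor has $\rho\le r_{w_i}$. Hence
\begin{equation}\label{product}
\rho(b^+)\le\prod_ir_{w_i}\quad\text{if }m\ge2,\qquad\rho(b^+)\le r'_{w_1}\quad\text{if }m=1.
\end{equation}
This needs an argument only when $\bG^F=\SL_n(\epsilon q)$ and $p\mid q-\epsilon$. There $O_p(\F)=1$ forces $m=1$, or else $m=2$ and $p\nmid w_1w_2$. We follow Macdonald's count for $\operatorname{PSL}_n$ \cite{Mac}. Let $\tilde b$ be the block of $\GL_n(\epsilon q)$ over $b^+$. Then
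\[ (q-\epsilon)_p\,|Z(\bG^F)|_p\,k(b^+)=\sum_{\lambda_1,\lambda_2,z}\ \sum_\chi\chi(z)/\chi(1). \]
Here $\lambda_1,\lambda_2$ are linear characters of $p$-power order, $z\in Z(\bG^F)_p$, and $\chi$ runs over the characters of $\tilde b$ fixed by both $\lambda_i$. If $|\langle\lambda_1,\lambda_2\rangle||\langle z\rangle|=p^j$, the inner sum is $\prod_ik_{N_i}(w_i/p^j)$. There are at most $2p^{2j}$ such triples, and \eqref{product} follows.

Next we bound $|\Gamma|$. On a single factor, $O^{p'}(W)$ consists of the elements of $G(e_i,e_i,w_i)$ that induce even permutations. Modulo this group, a $p'$-subgroup of its normalizer has order at most $2(p-1)$ and exponent dividing $p-1$. Let $\Pi\le S_m$ be the $p'$-group induced by $\hat W$ on the factors. Let $h$ be the larger of $4$ and the largest element order in $S_m$, so $h\le\max(4,3^{m/3})$. Then
\begin{equation}\label{twobounds}
|\Gamma|\le(2(p-1))^m|\Pi|\qquad\text{and}\qquad|\Gamma|\le2(p-1)^4h^2.
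\end{equation}
The first bound is $|\Gamma|\le|\hat W:O^{p'}(W)|$. For the second, $N_{\tilde\bG^F}(T,e)$ induces a subgroup $\Pi_0$ of $\Pi$ that is cyclic or of order $4$. Set aside a factor $|\Pi_0|\le h$. The diagonal automorphisms then contribute at most $p-1$ in $\hat W/W$ and $p-1$ in $\Gamma_0$, or at most $4$ in all. A generating field automorphism contributes at most $(p-1)^2h$, and a graph automorphism at most $2$.

If $p\ge5$, use the first bound for $m\le2$ and the second for $m\ge3$. Lemma \ref{numbers} gives $|\Gamma|\rho(b^+)\le1/c$.

Suppose that $p=3$ and some $w_i\ge6$. For $m=1$ we get $|\Gamma|\rho(b^+)\le\frac4{15}$. For $m\ge2$ we have $\rho(b^+)\le\frac1{24}(\frac8{27})^{m-1}$. By \eqref{twobounds}, $|\Gamma|\le32,128,512$ for $m=2,3,4$, and $|\Gamma|\le32\cdot3^{2m/3}$ for $m\ge5$. The product is always below $0.56$.

Finally suppose that $p=3$ and all $w_i\le5$. Then $m\ge2$, and each factor satisfies Lemma \ref{indexp}. The factors of $D$ are its minimal nontrivial subgroups closed under all the groups $O^{3'}(\Aut_\F(Q))$, so $\Aut_\F(D)$ permutes them. Lemma \ref{pprime} and Corollary \ref{three}(2) apply.

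\subsection{Exceptional groups}\label{exceptional}

Let $b$ belong to the semisimple $p'$-element $s$ of the dual group, and let $\bH=C^\circ(s)$. We use the description of blocks in \cite{E1,KM1,BDR}. A defect group in $\bG^F$ is an extension of a toral subgroup $T$ by a Sylow subgroup of $W^\circ$. Here $W^\circ$ is the relative Weyl group of a unipotent $d$-cuspidal pair of $\bH^F$, and $d$ is the order of $q$ modulo $p$. If $\mathbf M$ is dual to the smallest Levi subgroup containing $\bH$, then $Z(\mathbf M)^F_p$ is normal in the fusion system.

For a simple factor of $\bH$, let $r$ be the number of characters in its unipotent blocks divided by the order of its Sylow $p$-subgroup. These characters correspond to the classes of pairs $(t,\lambda)$, where $t$ is a $p$-element and $\lambda$ is a unipotent character of $C(t)$.

Suppose that the factor is split of rank $l$ with exponents $m_i$, and that $N=(q-1)_p>1$. The number $n_p$ of classes of $p$-elements is the average of $|\mathbf T_w^F|_p$ over its Weyl group $W_1$. If $w$ has a fixed space of dimension $a$, then $|\mathbf T_w^F|_p\le N^ap^{(l-a)/(p-1)}$. By the Shephard--Todd formula,
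\begin{equation}\label{np}
n_p\le\frac1{|W_1|}\prod_{i=1}^l\big(N+p^{1/(p-1)}m_i\big).
\end{equation}
In $E_6$, $E_7$ and $E_8$ each $C(t)$ has at most $30$, $76$ and $166$ unipotent characters. For $p=3$ this gives $r\le0.0302$, $0.042$ and $0.017$. For $E_8$ with $p=5$ it gives $r\le0.003$. The case $q\equiv-1\pmod p$ is the same with $-q$ in place of $q$.

\emph{The case $p\ge5$.} Suppose that $|D:T|=p$. Then $D$ contains a Sylow subgroup of a subsystem subgroup of type $A_{p-1}$, so $|D'|\ge p^3$, and Lemma \ref{indexp} applies. Otherwise $b$ is the principal $5$-block of $E_8(q)$ with $q\equiv\pm1\pmod5$. Then $|\Gamma|\le2$, and Lemma \ref{gamma} applies.

\emph{The case $p=3$.} Now $9$ divides $|W^\circ|$, so $\bG$ has type $F_4$ or $E_n$. We name the groups as for $q\equiv1\pmod3$. Since $Z(\mathbf M)^F_3$ is central, $\bH^F$ has no factor $A_2(q^i)$. It has no factor $A_5(q)$ or $E_6(q)$ unless $\bG$ has type $E_6$. The centralizers of $3'$-elements then leave the following cases.
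\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{llll}
&\text{factors of }\bH^F&\rho(b^+)\le&|\Gamma|\le\\ \hline
\text{(i)}&A_3A_3,\ A_4A_3,\ A_4A_4,\ D_4^\pm A_3,\ D_5^\pm A_3&\frac{19}{81}\cdot\frac8{27}&8\\
\text{(ii)}&A_6,\ A_7,\ D_6,\ D_7^\pm,\ D_8,\ E_7,\ E_8&\frac1{20}&8\\
\text{(iii)}&F_4,\ {}^2E_6&\frac{97}{729}&4\\
\text{(iv)}&A_5A_1\text{ in }E_6&\frac1{15}&8\\
\text{(v)}&E_6\text{ in }E_6&0.272&2\\
\text{(vi)}&E_8,\text{ with cuspidal pair of type }D_4&\frac{134}{729}&2
\end{array}
\]
In (i)--(iii) there may be further factors of type $A_1$, which have $r\le1$. The block has maximal defect in its Lusztig series except in (vi). In each row the product of the last two entries is below $0.56$, so it remains to justify the entries.

Rows (i) and (ii) follow from Lemma \ref{numbers} and \eqref{np}. Row (iv) is the count in \eqref{product} with $w=6$. In row (v), restriction from the adjoint group multiplies the number of characters by at most $3$ and divides the order of the defect group by $3$.

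For $F_4$, and for ${}^2E_6$, which has the same $3$-fusion, the average over the Weyl group is
\[ n_3=\frac{(N+1)(N+5)(N+7)(N+11)}{1152}+\frac{N^2+3N+1}9\le6(N/3)^4. \]
There are at most $37$ unipotent characters for $t=1$ and at most $12$ for $t\ne1$, and the Sylow subgroups have order $9N^4$. This gives (iii).

In row (vi) also $|D|=9N^4$. By \cite[Th\'eor\`eme B]{E1} (see also \cite{KM2}), a pair $(t,\lambda)$ with $\lambda$ in the principal series belongs to the principal block. So for a character of $b$, the group $C(t)$ contains a Levi subgroup of type $D_4$. The classes of such $t$ are counted by the same average over $W(F_4)$. Outside the principal series there are $54$ unipotent characters for $t=1$ and at most $16$ for $t\ne1$. This gives (vi).

It remains to bound $\Gamma$. In all rows $W$ is generated by involutions, so $\Gamma_0$ has exponent at most $2$. In (i) and (ii), $\hat W/W$ is a section of $N_{W(\bG)}(W(\bH))/W(\bH)$. This has exponent at most $4$ in $E_8$, where $\Gamma$ is cyclic. It has exponent at most $2$ in $E_7$, where $\Gamma$ has a cyclic subgroup of index at most $2$.

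In (iii) and (vi) we have $\hat W=W$, so $|\Gamma|\le4$, and $|\Gamma|\le2$ in $E_8$. The exception is $F_4(2^f)$, where $|\hat W:W|\le2$ and $\Gamma$ is cyclic. In (iv) and (v) we have $\hat W\le W\times\langle-1\rangle$, with $|\Gamma_0|\le4$ and $\Gamma_0=1$ respectively.

Lemma \ref{gamma} now gives $\rho(B)\le1/c$ in every case. This completes the proof of Theorem \ref{almost}, and with it the proof of Theorem \ref{main}. \qed

\end{document}
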